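# The regular polygon minimizes the first Robin eigenvalue

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every n ≥ 3 and every positive Robin parameter, the regular n-gon is the unique minimizer of the first Robin eigenvalue among simple polygons of given area with at most n sides. The proof is built on the area–angle proportional decomposition of Solynin and Zalgaller.

## 1. Introduction

For a bounded Lipschitz domain Ω ⊂ ℝ² and β > 0, the first Robin eigenvalue is

$$\lambda_\beta(\Omega)=\min_{0\ne v\in H^1(\Omega)}\frac{\int_\Omega|\nabla v|^2+\beta\int_{\partial\Omega}v^2}{\int_\Omega v^2}.$$

**Theorem 1.** *Let n ≥ 3 and β > 0. Let P be a simple polygon, convex or not, with at most n sides, and let R be the regular n-gon of the same area. Then λ_β(P) ≥ λ_β(R), with equality only if P is congruent to R.*

The same statement at fixed perimeter follows, since the regular n-gon has the largest area and λ_β decreases under dilation.

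**Previous results.** Bossel [Bo] and Daners [Da] proved that the ball minimizes λ_β among all domains of given volume. The polygonal question is recorded as open, even for triangles, in [KW, §13]. The best results I know are the following.

- The square is optimal among rectangles (Keady and Wiwatanapataphee [KW]).
- Carbotti, Cito and Pallara [CCP] study the minimization in a class of generalized polygons.
- Chen and Cheng [CC] prove monotonicity of λ_β along the sequence of regular polygons.
- For Robin torsion, the regular polygon is optimal among tangential polygons (Gui, Hu, Li and Yang [GHLY]).
- The Dirichlet problem (β = ∞) was recently settled by Wang [Wa] and Li [Li], and Dirichlet torsion by Wang and by Bogosel, Bucur and Fragalà [BBF].

To my knowledge, Theorem 1 is new for every n, including n = 3 and n = 4. Letting β → ∞ recovers the Dirichlet eigenvalue inequality.

**Method and credit.** For logarithmic capacity, Solynin and Zalgaller [SZ] attach triangles to the sides of a polygon, with apex angle proportional to area. They compare each piece with a symmetric one and finish by concavity in the angle. The Dirichlet proofs follow this plan, and so do we. Section 2 adapts the partition of [BBF] to the shifted proportionality used in [Wa, Li]. Lemma 3 uses a convolution identity from [Li].

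Two steps need new arguments in the Robin case.

1. The Dirichlet symmetrizations that make a triangle isosceles do not control the Robin boundary term. We reduce to *right* triangles instead (Sections 3 and 4).
2. There is no scale invariance, so convexity in the angle is needed for every β. We obtain it from inequalities of Temple type, in which a wider triangle serves as a reference (Sections 5–7).

**Conventions.** A *cell* is a bounded open convex polygon U with a distinguished side, its *base*. Its *opening* α(U) is π minus the sum of the two base angles. Equivalently, it is π minus the sum of the exterior angles at the vertices off the base.

We write λ(U) = λ₁(U) < λ₂(U) ≤ … for the eigenvalues with the Robin condition on the base and the Neumann condition elsewhere. The number λ(U) strictly decreases when U is dilated by a factor greater than 1. Ground states are bounded, and they are smooth and positive up to the open sides.

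## 2. A proportional partition

**Lemma 2.** *Let P be a simple polygon with k sides, let 0 < δ < 2π/k, and put γ = (2π − kδ)/|P|. Up to a null set, P is a finite disjoint union of cells U with bases in ∂P and α(U) ≥ δ + γ|U|.*

*Proof.* Let K be the convex hull of P, with sides e₁, …, e_M. Let μ be γ times area measure on P, plus a mass δ at each vertex of P that is not a vertex of K. Its total mass is 2π − Mδ. For a cell Q ⊂ K with base in ∂K, let Q° be the union of Q and its open base. Call Q *good* if α(Q) ≥ δ + μ(Q°).

*Step 1: K can be partitioned into good cells.* Let d_i be the distance to the line of e_i. For w in the simplex {w_i ≥ 0, Σw_i = 1}, put

$$Q_i(w)=\{x\in\operatorname{int}K:\ w_i/d_i(x)>w_j/d_j(x)\text{ for all }j\ne i\}.$$

The sets Q_i(w) with w_i > 0 are cells with bases e_i, and they partition K up to a null set. On {w_i > 0}, the function α(Q_i) is continuous and μ(Q_i°) is lower semicontinuous. So O_i = {w : w_i > 0 and Q_i(w) is not good} is open.

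Suppose the O_i cover the simplex. A subordinate partition of unity is a continuous self-map of the simplex that maps each face into itself, so it is onto. A preimage of the barycentre lies in every O_i. There all w_i are positive, and

$$2\pi=\sum\alpha(Q_i)<M\delta+\sum\mu(Q_i^\circ)\le2\pi,$$

which is absurd. Hence some w lies in no O_i.

*Step 2: removing vertices.* Let Q be good, with opening α, and let Z ∈ Q° be a vertex of P. The cell Q lies in the triangle with the same base and base angles. Rotate a line through Z from the direction of one lateral side of this triangle to that of the other. It cuts Q into cells Q₁, Q₂ with openings τ and α − τ, where τ runs over [0, α]. Moreover μ(Q₁°) + μ(Q₂°) ≤ μ(Q°) − δ.

The set of τ where Q₁ is not good and the set where Q₂ is not good are therefore disjoint. They are open, and they contain 0 and α respectively. So for some τ both cells are good. After finitely many such cuts, no Q° contains a vertex of P.

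*Step 3.* Now ∂P meets each Q in disjoint chords, none of which ends in the open base e. Each component U of P ∩ Q is thus convex.

If U is adjacent to e, then e ⊂ ∂P. Take e as its base; then α(U) ≥ α(Q). Otherwise take as base the chord on ∂U that separates U from e. This chord cuts from Q a cell Q′ ⊃ U whose vertices off its base are vertices of Q off e. So α(U) ≥ α(Q′) ≥ α(Q). In both cases α(U) ≥ δ + γ|U|. ∎

## 3. From cells to right triangles

**Lemma 3.** *Let U be a cell with α(U) > 0, and let U₀ be the triangle with the same area and base angles. Then λ(U) ≥ λ(U₀), strictly if U is not a triangle.*

*Proof.* Let the base angles be πa and πa′, and put μ = a + a′ < 1. Map the strip ℝ × (0, π) conformally onto U and onto U₀, with y = 0 going to the base. With w = e^{x+iy}, the Schwarz–Christoffel formula gives the area densities

$$\rho=C|w|^{2a}\prod_j|w+r_j|^{-2\mu_j},\qquad \rho_0=C_0|w|^{2a}|w+1|^{-2\mu},$$

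where r_j, μ_j > 0 and Σμ_j = μ. Both are even and 2π-periodic in y, and increasing for 0 < y < π.

As in [Li, §2], there is a probability measure ν on the cylinder with

$$\rho(x,y)=\int\rho_0(x-s,y-\tau)\,d\nu(s,\tau).\tag{1}$$

Indeed, by Feynman's formula the product in ρ is an average of functions (Σs_j|w+r_j|²)^{−μ} = (|w−w₀|² + d²)^{−μ}, where s_j > 0 and Σs_j = 1. For d > 0,

$$(|w-w_0|^2+d^2)^{-\mu}=\frac{1-\mu}{\pi}\int_{\mathbb C}|w-\zeta|^{-2\mu}\frac{d^{2-2\mu}\,dA(\zeta)}{(|\zeta-w_0|^2+d^2)^{2-\mu}}.$$

Each |w|^{2a}|w−ζ|^{−2μ} is a multiple of a translate of ρ₀. This gives (1), and ν has mass one because the areas agree. If U is not a triangle, ν has a positive density.

Let u be the ground state of U, transferred to the strip, and let v be its increasing rearrangement in y. This rearrangement does not increase the Dirichlet integral [Ka], and v(x,0) = min_y u(x,y) ≤ u(x,0). Also ∫ρv² ≥ ∫ρu² by the Hardy–Littlewood inequality. Hence

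$$J(\rho):=\int|\nabla v|^2+\beta\int\sqrt{\rho(x,0)}\,v(x,0)^2dx-\lambda(U)\int\rho v^2\le0 .$$

Extend v evenly in y. The Hardy–Littlewood inequality on circles gives ∫ρ₀(x−s, y−τ)v² ≤ ∫ρ₀(x−s, y)v². Concavity of the square root gives

$$\sqrt{\rho(x,0)}\ge\int\sqrt{\rho_0(x-s,-\tau)}\,d\nu\ge\int\sqrt{\rho_0(x-s,0)}\,d\nu,$$

strictly if U is not a triangle. So J(ρ₀(·−s, ·)) ≤ 0 for some s, strictly in that case. The corresponding translate of v is the required test function on U₀. ∎

Next consider the triangle {0 < y < 1, t₂y < x < t₁y}, where 0 ≤ t₂ < t₁, with base on y = 1. It has a right or obtuse base angle. Let u be its L²-normalized ground state and λ its eigenvalue. Put f(x) = u(x,1) and Λ = λ + β².

The function e^{β(x²+y²)/2}u satisfies the Neumann condition on all three sides. Regularity for the Neumann problem on convex polygons [Gr, Ch. 4] gives u ∈ W^{2,p} for some p > 2. In particular u is C¹ on the closed triangle.

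**Lemma 4.** *We have −βxu ≤ u_x ≤ 0, u_y ≤ 0, y|u_x| ≤ x|u_y|, and f″ ≥ (β − Λ)f.*

*Proof.* We use a variational argument for vector fields, in the spirit of Rohleder [Ro]. Let Z be a continuous H¹ field, smooth up to the open sides, such that:

- ΔZ + λZ ≤ 0 componentwise;
- on each lateral side, Z is tangent and its tangential component has zero normal derivative;
- on the base, Z₂ ≥ 0 and ∂_yZ₁ + βZ₁ = 0.

We claim Z ≥ 0. Test with the componentwise negative part Z⁻, using logarithmic cutoffs at the corners. The lateral sides point into the closed first quadrant, so Z⁻ is tangent to them, and they contribute no boundary term. We obtain

$$\int|\nabla Z^-|^2+\beta\int_{\rm base}|Z^-|^2\le\lambda\int|Z^-|^2.$$

Thus Z⁻ is u times a constant vector. That vector is tangent to both lateral sides, so it is zero.

Apply the claim first to Z = −∇u. Then apply it to Z = ∇u + βu·(x,y), for which ΔZ + λZ = 2β∇u ≤ 0. This proves the first two assertions. For the second field, Z₂ vanishes on the base, so ∂_yZ₂ ≤ 0 there. This is the inequality for f″.

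Finally, ω = yu_x − xu_y solves Δω + λω = 0. It vanishes on the lateral sides and equals f′ + βxf ≥ 0 on the base. Since λ is below the first Dirichlet eigenvalue, ω ≥ 0. ∎

The tensor 𝖳 = ∇u⊗∇u − ½(|∇u|² − λu²)I is divergence free. So for every Lipschitz field V tangent to the lateral sides,

$$\int \mathsf T:\nabla V=\int_{\rm base}\Big(\tfrac12V_2(\Lambda f^2-f'^2)-\beta V_1ff'\Big)dx.\tag{2}$$

**Lemma 5.** *A triangle with an obtuse base angle has λ at least as large as the triangle with a right base angle and the same area and opening.*

*Proof.* Multiply the shorter lateral side by e^ε and the longer by e^{−ε}. This preserves area and opening, and it reaches the right triangle at some ε > 0. It suffices to show λ̇ = dλ/dε ≤ 0 along the way.

Rescale to the coordinates above; this only changes β. The deformation field V is linear, with V(t₂,1) = (t₂,1) and V(t₁,1) = −(t₁,1). We have λ̇ = −2∫𝖳:∇V + β∫f²∂_xV₁.

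Put ℓ = (t₁−t₂)/2 and s = t₂ + ℓ − x ∈ [−ℓ, ℓ]. By (2),

$$\ell\dot\lambda=\int sf_s^2-\Lambda\int sf^2-\beta\ell\big(t_1f(t_1)^2+t_2f(t_2)^2\big).$$

Lemma 4 gives 0 ≤ f_s ≤ βxf. In particular ∫sf² = ∫(ℓ²−s²)ff_s ≥ 0.

If Λ ≥ β, use sx ≤ ℓt₂ + ℓ² − s² for s ≥ 0. This gives ∫sf_s² ≤ βℓt₂f(t₂)² + β∫sf².

If Λ < β, then f is convex, so f_s ≤ βt₂f(t₂). This gives ∫sf_s² ≤ βℓt₂f(t₂)².

In both cases λ̇ ≤ 0. ∎

## 4. Proof of Theorem 1

Fix β. For 0 < θ < π/2 put t = tan θ and T = t². Let

$$\Delta(T,h)=\{0<y<h,\ 0<x<ty\},$$

with base on y = h. Let h(T) be the unique height for which λ(Δ(T,h)) = 1. The area of this triangle is

$$F(\theta)=\tfrac12h(T)^2\tan\theta .$$

The function F is smooth, by analytic perturbation theory.

**Proposition 6.** *Let β > 0 and 0 < θ₀ ≤ π/3, and let L be the tangent line of F at θ₀. Then L(0) < 0, and F(θ) > L(θ) for all θ ≠ θ₀ in (0, π/2).*

We prove this in Sections 5–7. Assuming it, we prove the theorem.

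Rescale P and β so that λ_β(P) = 1. Take θ₀ = π/n and write 2L(α/2) = s(α − δ). Then s > 0 and 0 < δ < 2π/n. By reflection, the regular n-gon with eigenvalue 1 has area 2nF(θ₀) = s(2π − nδ).

**Claim.** *If a cell satisfies |U| ≤ s(α(U) − δ), then λ(U) ≥ 1. Equality requires U to be the isosceles triangle of opening 2θ₀ and area 2F(θ₀).*

By Lemma 3 we may assume that U is a triangle, of opening α. If a base angle is at least π/2, then |U| ≤ L(α) + L(0) < F(α). Lemma 5 and dilation give λ(U) > 1.

Otherwise let the base angles be π/2 − θ₁ and π/2 − θ₂. Then

$$|U|\le L(\theta_1)+L(\theta_2)\le F(\theta_1)+F(\theta_2).$$

Cut U by a line perpendicular to the base into cells U₁, U₂ with areas in the ratio F(θ₁) : F(θ₂). The cell U_i has base angles π/2 − θ_i and π/2, and area at most F(θ_i). By Lemma 3, λ(U_i) ≥ 1. Hence λ(U) ≥ min λ(U_i) ≥ 1. Equality forces equality throughout the display, so θ₁ = θ₂ = θ₀. This proves the claim.

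Now suppose λ_β(R) ≥ 1, so that |P| = |R| ≤ s(2π − nδ). We must show that P is regular. Let P have k ≤ n sides and apply Lemma 2. Since γ ≥ 1/s, every cell satisfies the hypothesis of the claim. For the ground state u of P,

$$\int_Pu^2=\int_P|\nabla u|^2+\beta\int_{\partial P}u^2\ge\sum_U\lambda(U)\int_Uu^2\ge\int_Pu^2 .$$

So the bases cover ∂P, and every cell is the isosceles triangle of the claim. This forces γ = 1/s. Hence k = n, |P| = 2nF(θ₀), and there are exactly n cells.

Their bases are therefore the n sides of P, which thus have equal length. Every angle of P is at least π − 2π/n, and the angle sum forces equality. So P is regular. ∎

## 5. Estimates for right triangles

Pull Δ(T,h) back linearly to {0 < x < y < 1}, with L² norm ‖·‖. Its energy becomes A + B + C, where

$$A(v)=\frac1{Th^2}\int v_x^2,\qquad B(v)=\frac1{h^2}\int v_y^2,\qquad C(v)=\frac\beta h\int_0^1v(x,1)^2dx .$$

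For h = h(T), let u be the normalized ground state and put

$$p=A(u),\quad q=B(u),\quad b=C(u),\quad D=p+q+\tfrac b2,\quad m=\frac pD .$$

Then p + q + b = 1 and p, b > 0. First-order perturbation theory gives

$$\frac{d\log h^2}{d\log T}=-m,\qquad F'(\theta)=\tfrac12h^2(1+T)(1-2m).\tag{3}$$

In particular h(T) is strictly decreasing.

**The square.** Let k₁ and k₂ solve kh + arctan(k/β) = π/2 and 3π/2 respectively. The left side is concave in k and vanishes at 0, so k₂ ≥ 3k₁. The first two eigenvalues of Δ(1,h) are 2k₁² and k₁² + k₂² ≥ 10k₁². Hence h(1) = √2 arctan(√2β).

**The strip.** Expanding ∫(v′ + k₁tan(k₁y)v)² ≥ 0 gives, for 0 ≤ y₀ < h,

$$\int_{y_0}^hv'^2+\beta v(h)^2\ge k_1^2\int_{y_0}^hv^2+k_1^2y_0\,v(y_0)^2 .\tag{4}$$

So B + C ≥ k₁²‖·‖². Put h(∞) = arctan β, the height at which k₁ = 1.

The form h²(A + B + C − ‖·‖²) is a concave function of (1/T, h²). Therefore **h(T)² is a concave function of 1/T ∈ [0, ∞).**

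**The equilateral triangle.** For j = 1, 2 let κ_j solve

$$\tfrac32\kappa h+\arctan(\kappa/\beta)+\arctan(\kappa/2\beta)=j\pi.$$

As above, κ₂ ≥ 2κ₁. With φ = arctan(β/κ) − κh, the function

$$\cos(\kappa y+\varphi)+2\cos(\sqrt3\kappa x/2)\cos(\kappa y/2-\varphi)$$

is an eigenfunction of Δ(3,h) with eigenvalue κ², for κ = κ₁ and κ = κ₂.

By Lamé's formula [Mc], the Neumann eigenvalues of Δ(3,h) begin with 0, ν, 3ν, where ν = 4π²/(9h²). Since κ₁² < ν, we have λ₁ = κ₁². Hence

$$h(3)=\tfrac23(\arctan\beta+\arctan2\beta)\le2h(\infty).$$

If κ₂² < 3ν, then λ₂ = κ₂² ≥ 4λ₁. As β grows from 0, κ₂² increases continuously from ν, and λ₂ is nondecreasing. So in the remaining case λ₂ ≥ 3ν. In all cases λ₂ ≥ 3λ₁ for Δ(3,h).

**Lemma 7.** *For every β > 0:*

- *(a) h(T)² ≤ 1.19 h(1)² for all T.*
- *(b) h(1) ≤ 1.08 h(3). Hence h(3)² ≥ (6/7)h(1)², and h(3)² ≥ 0.72 h(T)² for all T.*
- *(c) h(27)² ≥ (9/16)h(1)² and h(33)² ≥ (3/5)h(3)².*

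*Proof.* (a) Let j be the first zero of the Bessel function J₀, so 5.783 < j² < 5.7832. Let r < j solve J₁(r) = βJ₀(r). The test function J₀(y) shows that h(T) ≤ r.

Put X = r² and ϱ² = 1.19. The partial fraction expansions of J₁/J₀ and of the tangent give

$$\frac\beta r\ge\frac12+\frac{0.3458X}{5.784-X},\qquad \frac1{\sqrt2\,r}\tan\frac r{\sqrt2\varrho}\le\frac1{2\varrho}+\frac{X/(12\varrho^3)}{1-2X/(\pi\varrho)^2}\le0.4584+\frac{0.377X}{5.872-X}.$$

After clearing denominators, the lower bound minus the upper bound is at least 1.412 − 0.635X + 0.0728X². This has negative discriminant, so it is positive. Hence r ≤ ϱh(1).

(b) The function 1.08h(3) − h(1) vanishes at β = 0. Its derivative has the sign of 0.08(1+2β²)² − β², so its only interior local minimum is at β = √2. Its value there exceeds 0.008.

(c) We first show that h = h(3) satisfies

$$h^{-2}\ge(2\beta h)^{-1}+2/9.\tag{5}$$

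Put x = 3h/2 < π and Y = x². We have cot x = 2σ/3 − 1/(3σ) with σ = 1/(2β), and this increases with σ. So (5) is equivalent to

$$x\cot x\le1-\frac{8Y}{81}-\frac{2.25Y}{10.125-Y}.$$

Partial fractions give x cot x ≤ 1 − 2Y/(π²−Y) − (1/3 − 2/π²)Y. It therefore suffices that 0.031 + 2/(9.87−Y) ≥ 2.25/(10.125−Y). This follows from 1.14 − 0.37Y + 0.031Y² > 0.

Next consider Δ(T,1) with Robin parameter β′. Let k tan k = β′ with 0 < k < π/2, and put X = k² < 2.5. Then 1/X = 1/β′ + g(k), where g(k) = k⁻² − k⁻¹cot k increases from 1/3 to 4/π², and g(1) < 0.358. We claim that for 0 ≤ w ≤ 1,

$$Tw^2X\le4(1+X/3)(1-w)\quad\Longrightarrow\quad\lambda(\Delta(T,1))\ge X(1+w).\tag{6}$$

The vertical slice starting at y₀ = x/t has length l = 1 − y₀. Its lowest Neumann–Robin eigenvalue k_l² satisfies

$$k_l^{-2}=l/\beta'+l^2g(lk_l)\le l(1-Xy_0/3)/X.$$

Since y₀/(1−y₀) ≥ 4y₀², this gives k_l² ≥ X + 4X(1+X/3)y₀². On each vertical slice, use this bound with weight 1 − w and (4) with weight w. On each horizontal slice, use ∫(v_x + wXxv)² ≥ 0. The terms on the hypotenuse cancel, and (6) follows.

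To prove h(T) ≥ ϱh(T₀), take β′ = βϱh(T₀). By scaling we need X(1+w) ≥ ϱ²h(T₀)². Now h(T₀)⁻² ≥ (2βh(T₀))⁻¹ + g₀, with g₀ = g(k)/2 for T₀ = 1 and g₀ = 2/9 for T₀ = 3. So it suffices that

$$(1+w)\big(\varrho+(2g_0-\varrho g(k))X\big)\ge2\varrho^2 .$$

The following choices of w satisfy this. We check the hypothesis of (6) for each.

- For T = 27, T₀ = 1, ϱ = 3/4, take w = (4.5−X)/(9+X). The hypothesis reads 162 − 402.75X + 281X² − (73/3)X³ ≥ 0. For X ≤ 1, replace X³ by X² to get a quadratic with negative discriminant. On [1, 2.5] the cubic is increasing.
- For T = 33, T₀ = 3, ϱ² = 3/5 and X ≤ 1, take w = (2.556−X)/(4.644+X). The hypothesis follows in the same way from 38.7 − 157.2X + 161.5X² > 0.
- In the same case with X ≥ 1, take w = (0.426−0.13X)/(0.774+0.13X). Both w and w²X decrease, and at X = 1 the hypothesis holds because 3.54 < 3.58. ∎

**Lemma 8.** *Let h = h(T).*

- *If T ≤ 1, then λ₂ ≥ 4.2, and TA + B + C ≥ 4‖·‖² on u^⊥.*
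- *If 1 ≤ T ≤ 3, then λ₂ ≥ max{(1 + 9/T)/2, 18/7}. At T = 3, λ₂ ≥ 3.*

*Proof.* The form TA + B + C is the energy of Δ(1,h). Note also that h²λ(Δ(T,h)) increases with h.

For T ≤ 1, Lemma 7(a) gives 2k₁² ≥ 1/1.19. So λ₂ ≥ 10k₁² ≥ 4.2. For a unit vector v ⊥ u, the values of TA + B + C at u and v sum to at least 12k₁² > 5. The value at u is at most 1.

For 1 ≤ T ≤ 3 we have 2k₁² ≥ 1, and

$$A+B+C\ge T^{-1}(TA+B+C)+(1-T^{-1})k_1^2\|\cdot\|^2.$$

So λ₂ ≥ (1 + 9/T)/2. Also λ₂ ≥ λ₂(Δ(3,h)) ≥ 3h(3)²/h². ∎

**Lemma 9.** *If T ≤ 1/3, then m ≤ T/(3 + 9T/4).*

*Proof.* Rescale to height 1, which leaves m unchanged. Use the notation of Lemma 4, with t₂ = 0 and t₁ = t. Now p + q + b = λ and D = λ − b/2.

Put ξ = x/y. Apply (2) to V = (x,y) and to V = y((4Tξ−ξ³)/3, ξ²). With Π = (Λ−β)f² − f′², we get

$$\lambda-b=\tfrac12\int\Pi-\tfrac\beta2tf(t)^2,$$

$$\tfrac{4T}3p+\int\big(2\xi+\tfrac23\xi^3\big)u_xu_y=\lambda\int\xi^2u^2+\tfrac12\int x^2\Pi-\tfrac\beta2t^3f(t)^2 .$$

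Since T ≤ 1, we have λ ≥ 2k₁² ≥ 2β/(1+β/2) ≥ 2β − β². So Λ − β ≥ β. Integrating by parts and using 0 ≤ −f′ ≤ βxf,

$$\int(T/3-x^2)\Pi\ge\tfrac13\big(2(\Lambda-\beta)-\beta\big)\int x(T-x^2)f|f'|\ge0 .$$

Also ∫ξ²u² ≤ T/3, because u decreases in x. Hence the right side of the second identity is at most λT/3 + (λ−b)T/3 = 2TD/3.

On the left, |u_x| ≤ ξ|u_y| gives ∫ξu_xu_y ≥ p. With Cauchy–Schwarz it also gives ∫ξ³u_xu_y ≥ ∫ξ²u_x² ≥ p²/q. Since q ≤ (1−m)D, we obtain

$$m\Big(3+2T+\frac m{1-m}\Big)\le T.$$

If m > T/(3+9T/4), then m/(1−m) > T/4, which contradicts this inequality. ∎

## 6. Two inequalities with a reference triangle

Fix T and h = h(T). Choose T₁ ∈ (T, ∞] and 0 ≤ c ≤ h(T₁)²/h². Put

$$z_1=T/T_1,\qquad a=1-z_1,\qquad E=1-c,\qquad \vartheta=1-\sqrt c,$$

so that E = 2ϑ − ϑ². By the choice of c, the form H = z₁A + B + √c C − c‖·‖² is nonnegative. Moreover,

$$\mathcal E:=A+B+C-\|\cdot\|^2=aA+H+\vartheta C-E\|\cdot\|^2,\qquad H(u)=(E-am)D-\tfrac12\vartheta^2b .\tag{7}$$

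In particular E > am.

The first inequality is a variant of Temple's.

**Lemma 10.** *Let 1 < G ≤ λ₂ and ε = E/(G−c). For z > z₁ put r = h(T/z)²/h², Z = (z−z₁)/a and μ = (r−c)/E. Assume either z < 1, or z > 1 with z₁ = c = 0 and r < G. Then*

$$(1-\varepsilon)\,m\,(1-z)\ge(1-r)(Z/\mu-\varepsilon).\tag{8}$$

*Proof.* If z < 1 and Z ≤ εμ, there is nothing to prove. Otherwise put

$$(Q_1,Q_2,Q_3)=(aA,\,H,\,\vartheta C),\qquad (w_1,w_2,w_3)=\big(Z,\,1,\,(\sqrt r-\sqrt c)/\vartheta\big).$$

Then every w_i exceeds εμ. Let v be the ground state for T/z, normalized by (u,v) = 1. We have

$$\sum w_iQ_i(v)=\mu E\|v\|^2,\qquad \sum Q_i(u,v)=E,\qquad \varepsilon\sum Q_i(v)\ge\varepsilon E+E(\|v\|^2-1).$$

So Σ(w_i − εμ)Q_i(v) ≤ μE(1−ε). Cauchy–Schwarz now gives E ≤ μ(1−ε)ΣQ_i(u)/(w_i − εμ).

Put φ(w) = (μ−w)/(w−εμ). Since ΣQ_i(u) = E, the last inequality says that ΣQ_i(u)φ(w_i) ≥ 0. By (7), this is

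$$D\big[am\,\varphi(Z)+(E-am)\varphi(1)\big]+\vartheta b\big[\varphi(w_3)-\tfrac12\vartheta\varphi(1)\big]\ge0 .$$

The second bracket equals

$$-\frac{(1-\sqrt r)^2\,\big(1+\varepsilon(\sqrt r+\sqrt c)/\vartheta\big)}{2(1-\varepsilon\mu)\big(1+\sqrt c-\varepsilon(\sqrt r+\sqrt c)\big)}\le0 .$$

So the first bracket is nonnegative. Clearing denominators gives (8). ∎

For z > 1 we have r > 1, and (8) with ε = 1/G yields

$$\frac{h(T/z)^2}{h(T)^2}\ge1+\frac{(G-1)(z-1)}{Gz-1}\,m .\tag{9}$$

When T ≤ 3 and G ≥ 2, the hypothesis r < G is automatic by Lemma 7(b).

**Lemma 11.** *Suppose σA + B + C ≥ G‖·‖² on u^⊥. Assume either σ = 1 and G > 1, or σ = T ≤ 1, G = 4, T₁ = 3 and c ≥ 0.72. Put ε = E/(G−c) and a₁ = a − ε(σ−z₁). Then F″(θ) > 0 provided*

$$\frac{a_1}m+\frac{(1-\varepsilon)a^2}{E-am}>\frac{4(1+T)}{T+m(1-T)}.\tag{10}$$

*Proof.* Let dots denote derivatives in log T. Then 𝓔̇ = (m−1)A + mB + (m/2)C. For v ⊥ u this gives 𝓔̇(u,v) = −ℓ(v), where ℓ(v) = A(u,v) + (m/2)C(u,v).

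Put 𝓡 = sup_{v⊥u} ℓ(v)²/𝓔(v). The lowest eigenvalue of 𝓔 is identically zero, so second-order perturbation theory gives 𝓔̈(u) = 2𝓡. That is,

$$\dot mD=2\mathcal R-m(1-m)D+m^2b/4 .$$

By (3), F″ has the sign of (T/(1+T) − m)(1−2m) − 2ṁ, which equals

$$\frac{T+m(1-T)}{1+T}-\frac{4\mathcal R+m^2b/2}{D}.\tag{11}$$

We now bound 𝓡. On u^⊥, the hypothesis and (7) give 𝓔 ≥ a₁A + (1−ε)(H + ϑC). Also (aA + H + ϑC)(u,v) = 0 for v ⊥ u. So for every real s,

$$\ell(v)=(1-as)A(u,v)-sH(u,v)+(m/2-s\vartheta)C(u,v).$$

Apply Cauchy–Schwarz and (7), and write ω = m/s. This gives

$$4\mathcal R+\frac{m^2b}2\le4D\Big[\frac{(1-as)^2m}{a_1}+\frac{s^2(E-am)}{1-\varepsilon}\Big]+\frac{bs^2}{1-\varepsilon}W(\omega),$$

where W(ω) = (ω−2ϑ)²/ϑ − 2ϑ² + (1−ε)ω²/2.

Choose s to minimize the square bracket. The minimum is the reciprocal of the left side of (10), and it is attained at

$$\omega=am+\frac{a_1(E-am)}{a(1-\varepsilon)}.$$

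By (11), it remains to show W(ω) ≤ 0.

If σ = 1, then ω = E, and W(E) ≤ −ϑ³ + ϑ⁴/2 < 0.

In the other case (1−ε)a ≤ a₁ ≤ a. So E ≤ ω ≤ ω₁, where ω₁ = E/(1−ε) = E(1+E/3). Since ϑ < 0.16, we have |ω₁ − 2ϑ| ≤ ϑ²/3 and (1−ε)ω₁²/2 ≤ 2ϑ²(1 − ϑ/3). Hence W(ω₁) ≤ ϑ³/9 − 2ϑ³/3 < 0. Convexity of W finishes the proof. ∎

The left side of (10) decreases in ε. So (10) may be checked with any upper bound ε₀ in place of ε.

## 7. Proof of Proposition 6

### Strict convexity for θ ≤ π/3

This is the range 0 < T ≤ 3. We apply Lemma 11 with c = c₀(1 + κm) and the parameters below. Each row is used between its first and last node. The first row is also used for T ≤ 1/3. The last column is explained below.

| nodes T | T₁ | c₀ | κ | (σ, G) | ε₀ | lower bounds for N − 2√(1+T) at the nodes |
|---|---|---|---|---|---|---|
| 1/3, 0.9, 1 | 3 | 0.72 | 0.76 | (T, 4) | 0.086 | 0.055, 0.075, 0.0013 |
| 1, 1.4 | 3 | 6/7 | 0 | (1, 3.5) | 0.055 | 0.60, 0.08 |
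| 1.4, 1.6 | 3 | 6/7 | 0.25 | (1, 3.3) | 0.059 | 0.38, 0.046 |
| 1.6, 1.9 | 27 | 9/16 | 0.31 | (1, 2.86) | 0.191 | 0.020, 0.048 |
| 1.9, 2.4, 3 | 27 | 9/16 | 0.36 | (1, 18/7) | 0.218 | 0.016, 0.030, 0.010 |

The pairs (σ, G) are admissible by Lemma 8. The bound c ≤ h(T₁)²/h² follows from Lemma 7 and (9). In the first row, use (9) with G = 4.2 and let z → ∞. In the other rows, use it with z = T and the listed G.

Put E₀ = 1 − c₀ and d = a + c₀κ. Then ε ≤ E₀/(G−c₀) ≤ ε₀ and E − am = E₀ − dm. From now on, a₁ is computed with ε₀.

**Case T ≤ 1/3.** Condition (10) follows if

$$\Psi(m):=\frac{1-0.391T}m+\frac{0.914a^2}{0.28-1.43m}-\frac{4(1+T)}{T+m(1-T)}>0 .$$

By Lemma 9, m ≤ m̄ := T/(3+9T/4) ≤ 4/45. On (0, m̄] we have T + m(1−T) ≥ 4m. Hence m²Ψ′(m) ≤ −0.869 + 0.443 + 0.25 < 0, and it suffices to consider m̄. There,

$$\frac{\Psi(\bar m)}{3+9T/4}=\frac{0.914(1-T/3)^2}{0.84-0.8T}-\frac{11}{16+5T}-0.391\ge\frac{0.914}{0.84}-\frac{11}{16}-0.391>0 .$$

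**Case 1/3 ≤ T ≤ 3.** Put M = 1 − T + dT/E₀, which is positive and concave in T on each row. Then

$$T+m(1-T)=Mm+(T/E_0)(E_0-dm).$$

By Cauchy–Schwarz, (10) holds, whatever the value of m, as soon as

$$N(T):=\sqrt{a_1M}+a\sqrt{(1-\varepsilon_0)T/E_0}>2\sqrt{1+T}.$$

The function N is concave on each row, so it lies above its chords. Between consecutive nodes T₋ < T₊, the function 2√(1+T) exceeds its chord by at most

$$\frac{(T_+-T_-)^2}{16(1+T_-)^{3/2}}.$$

This is less than 0.014 on [1/3, 0.9], less than 0.0003 on [0.9, 1], and less than 0.004 on every other interval. In each case it is below both endpoint values in the last column, which come from direct substitution. Thus F″ > 0 on (0, π/3].

By Lemma 7(a), F(0+) = 0. So every tangent at a point of (0, π/3] has L(0) < 0 and positive slope. In particular m < 1/2 at T = 3.

### The range θ > π/3

On this range the tangent at π/3 lies above all the earlier tangents. So it suffices to show that F lies strictly above the tangent at π/3.

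Let m denote its value at T = 3. Put

$$\zeta=\sqrt3\cot\theta\in(0,1),\qquad r=\frac{h(\tan^2\theta)^2}{h(3)^2},\qquad \eta=\frac{4\zeta(1-\zeta)}{\zeta+3}.$$

We have θ − π/3 < tan(θ − π/3) = √3(1−ζ)/(ζ+3). By (3), it is enough to prove

$$r+2\eta m\ge r_0:=\zeta+\eta=1-\frac{3(1-\zeta)^2}{\zeta+3}.\tag{12}$$

**Case ζ² ≤ 1/11.** The ratio r is concave in ζ². It is at least 1/4 at ζ² = 0 and at least 3/5 at ζ² = 1/11. So r ≥ 1/4 + 3.85ζ². Using ζ³ ≥ 0.4ζ² − 0.04ζ,

$$(\zeta+3)(r-r_0)\ge0.75-6.75\zeta+14.55\zeta^2+3.85\zeta^3\ge0.75-6.904\zeta+16.09\zeta^2>0 .$$

**Case 1/11 ≤ ζ² ≤ 1/9.** Here r ≥ 3/5 ≥ r₀.

**Case 1/3 ≤ ζ < 1.** Apply Lemma 10 at T = 3, with T₁ = 33, c = 3/5, G = 3 and z = ζ². Then E = 2/5, ε = 1/6 and Z = (11ζ² − 1)/10. Put

$$k=\frac{5(1-\zeta^2)}{12\eta},\qquad K=k+\frac16=1+\frac{5(1-\zeta)(3-\zeta)}{48\zeta}.$$

By (8) and the inequality Z/μ + Kμ ≥ 2√(KZ),

$$k(r+2\eta m-r_0)\ge k(1-r_0)+E(1-\mu)(Z/\mu-K)\ge k(1-r_0)-E(\sqrt K-\sqrt Z)^2 .$$

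Since √K ≤ (1+K)/2, the last expression is nonnegative if

$$\phi(\zeta):=\sqrt{\tfrac{25}{32}(1+1/\zeta)}-\tfrac5{96}(3/\zeta-1)\ \ge\ \psi(\zeta):=\frac{1-\sqrt Z}{1-\zeta}.$$

Both functions decrease on [1/3, 1): φ by differentiation, and ψ because √Z is concave. So the inequality follows from

$$\phi(1)>1.14>\psi(0.6),\qquad \phi(0.6)>1.23>\psi(0.4),\qquad \phi(0.4)>1.31>\psi(1/3).$$

This proves (12), and with it Proposition 6 and Theorem 1. ∎
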